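\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tmix}{T_{\rm mix}}

\begin{document}

\title[Convergence to equilibrium of the discrete Gaussian surface]{Convergence to equilibrium of the discrete Gaussian surface at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat bath dynamics of the $(2+1)$-dimensional discrete
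Gaussian surface, or integer-valued free field, in a box of side $L$ with
zero boundary conditions. We prove that at every temperature the inverse
spectral gap and the mixing time are at most $\exp(C(\log L)^6)$. A single
argument covers the rigid phase, the rough phase and the roughening point.
It uses systems of non-intersecting level lines to break the motion of the
surface into moves in thin rectangles.
\end{abstract}

\maketitle

\section{Introduction, model and results}

Attach an integer height $\varphi_x$ to each site of an $L\times L$ box, and
give the resulting surface the weight
$\exp(-\beta\sum_{x\sim y}(\varphi_x-\varphi_y)^2)$. This is the discrete
Gaussian model, one of the two standard models of a crystal surface; the
other is the solid-on-solid (SOS) model. The surface is rigid for large
$\beta$ and rough for small $\beta$ \cite{FS}, see also \cite{La}. In both
phases its single-site dynamics is expected to reach equilibrium in a time
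of order $L^2$, up to logarithmic factors.

Polynomial bounds for $(2+1)$-dimensional surfaces are known in models with
a special structure. For plane partitions, Caputo, Martinelli and Toninelli
\cite{CMT} proved a uniform spectral gap and an almost linear mixing time
for every non-zero bias, and singled out the speed of convergence without
bias as an open problem. Almost diffusive bounds for that problem were
obtained in \cite{CMT2,LT} and, for the hexagon, in \cite{AT}. They rely on
the solvability of the dimer model and on the linear identity behind
Wilson's method \cite{Wi}. For the real-valued free field the mean height
solves the heat equation, and the mixing time is known precisely \cite{GG1}.

For integer heights with a gradient energy there is no such identity, and
much less is known. General cut-width arguments give nothing better than an
exponential in $L$. For the SOS model at low temperature a bound
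$\exp(o(L))$ is proved in \cite{CLMST}, where it is also shown that a hard
wall makes the mixing time exponentially large. A diffusive spectral gap is
known for a hierarchical version of the discrete Gaussian model at high
temperature \cite{BB}. For the planar Ising model with plus boundary, the
mixing time was shown to be at most $\exp(L^\varepsilon)$ in \cite{MT},
quasi-polynomial in \cite{LMST}, and very recently polynomial by Ganguly and
Gheissari \cite{GG2}. These proofs follow one interface between two phases
with exponentially decaying correlations, a picture which has no counterpart
for a rough surface. The lack of effective upper bounds for the
$(2+1)$-dimensional SOS and discrete Gaussian dynamics is pointed out in
\cite{GG2}.

Below we prove a quasi-polynomial bound for the discrete Gaussian model at
every $\beta>0$. To our knowledge it is the first bound of this kind at any
temperature, and the first sub-exponential bound in the rough phase. It falls
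short of the conjectured power law, and we do not treat the SOS model.

The idea is to cut the region where two ordered surfaces differ by means of
a third surface, which passes above both on one side and below both on the
other. The median of the three then interpolates between the first two. The
third surface is a staircase of about $\log L$ non-intersecting steps. Its
boundary condition can be very costly, but when maxima and minima are taken
this cost is passed on exactly to the two surfaces that we discard. The
staircase is built from the Lieb--Rivasseau inequality, and the construction
does not need to know whether the step free energy vanishes.

Two ingredients are borrowed. The coupling in Section \ref{coupling} is the
one used in \cite{GRST} to prove the four functions theorem. The reduction of
a mixing bound, by monotonicity, to weak Poincar\'e inequalities for a slowly
changing family of measures appears in \cite{GG2}. Here we carry it out with
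an increasing eigenfunction instead of censoring.

\subsection{The model}
Let $\Lambda=\{1,\dots,L\}^2$ and let $\partial\Lambda$ be the set of sites
outside $\Lambda$ with a neighbor in $\Lambda$. A \emph{configuration} is a
map $\varphi:\Lambda\cup\partial\Lambda\to\Z$. Its restriction to
$\partial\Lambda$ is its \emph{boundary condition}. Its weight is
\[
W(\varphi)=\exp\Big(-\beta\sum_{\{x,y\}}(\varphi_x-\varphi_y)^2\Big),
\]
where the sum is over the edges of $\Z^2$ that meet $\Lambda$. For a set $E$
of configurations, $W(E)$ is its total weight, and $Z^\tau(E)$ is the weight
of those elements of $E$ that have boundary condition $\tau$. We write
$Z^\tau$ for the partition function, $\mu^\tau=Z^\tau(\cdot)/Z^\tau$ for the
Gibbs measure, and $Z=Z^0$. Every constant boundary condition has partition
function $Z$.

\subsubsection{From heights to steps}
Let $R$ be a finite subgraph of $\Z^2$. A \emph{flow} on $R$ is an
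antisymmetric integer function $n$ on oriented edges, with weight
$\exp(-\beta\sum_e n_e^2)$, each edge being counted once. Let $G_R(u,v)$ be
the total weight of the flows with a unit source at $u$ and a unit sink at
$v$, divided by the total weight of the flows without sources. Put
$G=\sup_RG_R$ and $e_1=(1,0)$. The \emph{step free energy} is
\[
m=-\lim_{n\to\infty}\frac1n\log G(0,ne_1)\in[0,\beta];
\]
see Section \ref{corr} for the existence of the limit.

We identify the site $x$ with the square $x+[-1,0]^2$, so that $\Lambda$ is
the set of faces of the grid $\Lambda^*=\{0,\dots,L\}^2$. Rotating the
gradient by a right angle maps the configurations with boundary condition
$\tau$ bijectively onto the flows on $\Lambda^*$ whose sources are the jumps
of $\tau$.

The boundary of $\Lambda^*$ consists of two paths from $(0,0)$ to $(L,L)$.
The \emph{upper} one follows the left and top sides, and the \emph{lower} one
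follows the bottom and right sides. For $u$ on the upper path and $v$ on the
lower path, let $S(u,v)\subset\partial\Lambda$ consist of the sites which
border the upper path before $u$ or the lower path before $v$. The family
$\cS$ of these sets is closed under unions and intersections. For
$S=S(u,v)$ we have
\begin{equation}\label{onestep}
Z^{\one_S}/Z=G_{\Lambda^*}(u,v),
\end{equation}
and we define $I(S)=m(v_1-u_1)$. A boundary condition $\tau$ is
\emph{admissible} if all its level sets $\{\tau\ge j\}$ belong to $\cS$. Its
\emph{cost} is $I(\tau)=\sum_{j\in\Z}I(\{\tau\ge j\})$; this is a finite sum,
because $I(\emptyset)=I(\partial\Lambda)=0$. Taking the union and the
intersection of two sets in $\cS$ only sorts their endpoints along each path.
Hence, for admissible $\tau,\tau'$, the pointwise maximum and minimum are
admissible and
\begin{equation}\label{modular}
I(\tau\vee\tau')+I(\tau\wedge\tau')=I(\tau)+I(\tau').
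\end{equation}

Order $\partial\Lambda$ row by row from the bottom, and from left to right in
each row. We call $\tau$ \emph{elementary at level $a$} if $\tau=a+\one_S$,
where $a\in\Z$ and $S$ is an initial segment of this order. Such an $S$ is of
the form $S(u,v)$ with $u_1\le v_1$ and $|u_2-v_2|\le1$.

\subsection{Results}
To have a finite state space we let $\Omega$ be the set of configurations
with zero boundary condition and $|\varphi_x|\le L$ for all $x$, and we put
$\pi=\mu^0(\cdot\,|\,\Omega)$. In the heat bath dynamics every site is updated
at rate one from its conditional law under $\pi$. The generator is
\[
\cG f=\sum_{x\in\Lambda}\big(\pi(f\,|\,\varphi_y,\ y\ne x)-f\big).
\]
Let $\gap$ be the smallest positive eigenvalue of $-\cG$. Let $\tmix$ be the
first time at which the total variation distance from $\pi$ is at most
$1/(2e)$ for every initial configuration.

\begin{Theorem}\label{main}
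For every $\beta>0$ there exists $C(\beta)<\infty$ such that, for all $L\ge2$,
\[
\gap^{-1}\le \exp\big(C(\beta)(\log L)^6\big),\qquad
\tmix\le \exp\big(C(\beta)(\log L)^6\big).
\]
\end{Theorem}

The theorem also holds for the Metropolis dynamics with moves $\pm1$. Indeed,
the conditional law of one height decays geometrically away from its mode,
uniformly in the neighboring heights, so the two Dirichlet forms are
comparable.

From now on $\beta$ is fixed and $L$ is large. The letter $C$ denotes
constants which depend only on $\beta$ and may change from line to line. We
set
\begin{equation}\label{wdelta}
w=\lceil C_0\log L\rceil,\qquad \delta=e^{-7\beta w},
\end{equation}
where $C_0=C_0(\beta)$ is chosen in Lemma \ref{fluct} so that $w$ bounds the
typical height fluctuations.

Our second result is the equilibrium estimate behind Theorem \ref{main}. By
\emph{opposite thirds} of a rectangle with $b_1$ columns and $b_2$ rows we
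mean either its first and last $\lfloor b_1/3\rfloor$ columns, or its first
and last $\lfloor b_2/3\rfloor$ rows.

\begin{Theorem}\label{cut}
There exists $C_1=C_1(\beta)$ such that the following holds for large $L$,
with $k=C_1(\log L)^5$.
\begin{enumerate}
\item For every elementary $\tau$ one has $Z^\tau\ge Ze^{-I(\tau)-k}$.
\item For every rectangle $B\subset\Lambda$ with both sides at least
$C_1(\log L)^2$, there are opposite thirds $B^+,B^-$ of $B$ and an admissible
$\tau$ such that
\[
Z^\tau\big(\varphi\ge w\text{ on }B^+,\ \varphi\le-w\text{ on }B^-\big)
\ge Ze^{-I(\tau)-k}.
\]
\end{enumerate}
\end{Theorem}

These bounds are sharp up to the factor $e^{-k}$, since $Z^\tau\le
Ze^{-I(\tau)}$ for every admissible $\tau$ (Lemma \ref{upper}).

Section \ref{prel} collects the correlation inequalities that we use. In
Section \ref{dyn} we deduce Theorem \ref{main} from Theorem \ref{cut}, and in
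Section \ref{equil} we prove the latter.

\section{Preliminaries}\label{prel}

\subsection{Monotonicity}
By convexity of the square, for any two configurations,
\begin{equation}\label{super}
W(\varphi\vee\varphi')\,W(\varphi\wedge\varphi')\ge W(\varphi)\,W(\varphi').
\end{equation}
It follows that $\mu^\tau$ is stochastically increasing in $\tau$. Likewise,
the law of one height, conditioned on its neighbors and on lying in an
interval, is increasing in the neighbors and in the endpoints of the
interval. By the theorem of Ahlswede and Daykin \cite{AD}, \eqref{super} also
gives
\begin{equation}\label{AD}
W(E)\,W(E')\le W(E\vee E')\,W(E\wedge E')
\end{equation}
for any two sets of configurations, where $E\vee
E'=\{\varphi\vee\varphi':\varphi\in E,\varphi'\in E'\}$, and similarly for
$\wedge$.

The semigroup $e^{t\cG}$ preserves increasing functions. Therefore $-\cG$ has
an \emph{increasing} eigenfunction with eigenvalue $\lambda=\gap$, as observed
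in \cite{Na}. Indeed, increasing functions span $\R^\Omega$, so one of them,
say $g$, has a non-zero projection on the eigenspace. This projection is
$\lim_{t\to\infty}e^{\lambda t}e^{t\cG}(g-\pi(g))$, which is increasing.

\subsection{Correlation inequalities}\label{corr}
For a countable set $A\subset\R^n$ put $\rho(A)=\sum_{z\in
A}e^{-\beta|z|^2}$. Regev and Stephens-Davidowitz \cite{RS} proved that, for
a lattice $\cL$, a sublattice $\cM$ of any rank and $z\in\R^n$,
\begin{equation}\label{RS1}
\frac{\rho(\cM+z)}{\rho(\cM)}\le\frac{\rho(\cL+z)}{\rho(\cL)}\le1 .
\end{equation}
If $\cN$ is another sublattice, apply \eqref{RS1} to $\cM\cap\cN\subset\cM$
and sum over representatives $z$ of $\cN/(\cM\cap\cN)$. This gives their
inequality
\begin{equation}\label{RS2}
\rho(\cM)\rho(\cN)\le\rho(\cL)\rho(\cM\cap\cN).
\end{equation}
We use these for lattices of flows, or equivalently of gradients. In
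particular $G_R(u,v)\le1$, and $G_R(u,v)$ is increasing in $R$.

By Fourier expansion, $G_R(u,v)=\langle\cos(\theta_u-\theta_v)\rangle$ in the
Villain model on $R$, whose edge weight is $\sum_ne^{-\beta
n^2}e^{in(\theta_x-\theta_y)}$. This weight is the limit as $K\to\infty$ of a
chain of $K$ plane rotator edges with coupling $K/(2\beta)$. The following two
inequalities for plane rotators therefore hold for $G_R$; see \cite{AHPS} for
this way of transferring them. The first is
\begin{equation}\label{tri}
G_R(u,v)\ge G_R(u,z)\,G_R(z,v).
\end{equation}
To see it for rotators, fix $\theta_z=0$. Ginibre's inequality \cite{Gi} gives
$\langle\cos\theta_u\cos\theta_v\rangle\ge\langle\cos\theta_u\rangle
\langle\cos\theta_v\rangle$. Moreover
$\langle\sin\theta_u\sin\theta_v\rangle\ge0$, because given the cosines the
signs of the sines form an Ising ferromagnet.

The second is the Lieb--Rivasseau inequality \cite{Li,Ri}. Let $R\subset R'$
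be finite graphs. Let $\Sigma$ be a set of vertices of $R$ containing all
those that meet an edge of $R'$ not in $R$. For $u\in R$ and $v\in R'\setminus
R$,
\begin{equation}\label{LR}
G_{R'}(u,v)\le\sum_{z\in\Sigma}G_R(u,z)\,G_{R'}(z,v).
\end{equation}

For a single edge $G_R=e^{-\beta}$. By \eqref{tri} the sequence $G(0,ne_1)$ is
supermultiplicative. So $m$ exists, lies in $[0,\beta]$, and $G(0,ne_1)\le
e^{-mn}$. Reflecting in the vertical line through $v$ and using \eqref{tri}
again, we get $G(u,v)^2\le G(0,2|v_1-u_1|e_1)$, and hence
\begin{equation}\label{Gupper}
G(u,v)\le e^{-m|v_1-u_1|}.
\end{equation}

\subsection{Height fluctuations and the cost of a boundary condition}
Let $F_a$ be the event that $|\varphi_x-a|\le w$ for all $x\in\Lambda$.

\begin{Lemma}\label{fluct}
If $C_0$ in \eqref{wdelta} is large enough, then $\mu^\tau(F_a)\ge1-\delta/2$
for every $\tau$ with values in $\{a,a+1\}$.
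\end{Lemma}

\begin{proof}
Complete the square and use $\rho(\cL+z)\le\rho(\cL)$. This shows that
$\mu^0(e^{s\varphi_x})$ is at most its value for the real Gaussian field, so
at most $\exp(Cs^2\log L)$, for all $s\in\R$. The measure $\mu^\tau$ lies
stochastically between $\mu^a$ and $\mu^{a+1}$. Hence
\[
\mu^\tau(F_a^c)\le 2L^2\exp\big(-(w-1)^2/(C\log L)\big),
\]
with $C$ independent of $C_0$. This is at most $\frac12e^{-7\beta w}$ when
$C_0$ is large.
\end{proof}

\begin{Lemma}\label{upper}
For every admissible $\tau$ one has $Z^\tau\le Ze^{-I(\tau)}$.
\end{Lemma}

\begin{proof}
By \eqref{AD}, $Z^\tau Z\le Z^{\tau\vee j}Z^{\tau\wedge j}$ for every constant
$j$. Induction on $\max\tau-\min\tau$ gives $Z^\tau/Z\le\prod_j
(Z^{\one_{\{\tau\ge j\}}}/Z)$. Now apply \eqref{onestep} and \eqref{Gupper}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{dyn}

In this section we assume Theorem \ref{cut}. We first introduce a coupling
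under which maxima and minima of random surfaces have controlled laws. We use
it to join two typical surfaces by moves in thin rectangles, which shows that
the measures with elementary boundary conditions have no bottleneck. Finally
we lower the boundary condition one site at a time.

\subsection{A coupling adapted to maxima and minima}\label{coupling}
Fix a finite interval of heights, large enough for the finitely many measures
used below. Encode a configuration, including its boundary values, by the bits
$\one_{\{\varphi_x\ge j\}}$, listed in a fixed order $1,\dots,n$. This encoding
commutes with $\vee$ and $\wedge$. Let $U_1,\dots,U_n$ be independent and
uniform on $(0,1)$.

A \emph{strategy} is a sequence $p=(p_1,\dots,p_n)$ in which $p_i\in[0,1]$ is
a measurable function of $U_1,\dots,U_{i-1}$. Its \emph{output} $\xi(p)$ has
bits $\one_{\{U_i<p_i\}}$. Its \emph{likelihood} is
\[
\ell(p)=\prod_{i=1}^n\big(p_i\one_{\{U_i<p_i\}}+(1-p_i)\one_{\{U_i\ge p_i\}}\big),
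\]
which is almost surely positive. The coordinatewise maximum $p\vee p'$ and
minimum $p\wedge p'$ of two strategies are strategies, with outputs
$\xi(p)\vee\xi(p')$ and $\xi(p)\wedge\xi(p')$.

Call $p$ \emph{admissible} if its output is almost surely a configuration with
a deterministic admissible boundary condition $\tau_p$. This class is closed
under $\vee$ and $\wedge$. For such $p$ define
\[
Y(p)=\frac{W(\xi(p))}{\ell(p)\,Z\,e^{-I(\tau_p)}} .
\]

\begin{Lemma}\label{strat}
Let $p,p'$ be admissible strategies.
\begin{enumerate}
\item $Y(p\vee p')\,Y(p\wedge p')\ge Y(p)\,Y(p')$ almost surely.
\item $\bbE\big[Y(p)\one_{\{\xi(p)=\varphi\}}\big]\le\mu^{\tau_p}(\varphi)$
for every $\varphi$. In particular $\bbE[Y(p)]\le1$.
\item Let $\tau$ be admissible and let $E$ be a non-empty set of
configurations with boundary condition $\tau$ and heights in the fixed
interval. There is an admissible strategy with output in $E$ for which
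$Y=W(E)/(Ze^{-I(\tau)})$ almost surely.
\end{enumerate}
\end{Lemma}

\begin{proof}
For each $i$, the pair $\{p_i\vee p_i',p_i\wedge p_i'\}$ equals
$\{p_i,p_i'\}$. So $\ell(p\vee p')\ell(p\wedge p')=\ell(p)\ell(p')$, and (1)
follows from \eqref{super} and \eqref{modular}.

Given $U_1,\dots,U_{i-1}$, the indicator that bit $i$ takes a prescribed
value, divided by the $i$-th factor of $\ell(p)$, has mean at most $1$. Hence
$\bbE[\one_{\{\xi(p)=\varphi\}}/\ell(p)]\le1$, and (2) follows from Lemma
\ref{upper}.

For (3), let $\nu=\mu^\tau(\cdot\,|\,E)$. Let $p_i$ be the $\nu$-probability
that bit $i$ equals $1$, given the bits produced so far. The output has law
$\nu$, and $\ell(p)=\nu(\xi(p))=W(\xi(p))/W(E)$.
\end{proof}

\subsection{An estimate for thin rectangles}
Call a rectangle \emph{thin} if one of its sides is less than $C_1(\log
L)^2$. Let $\tau$ be elementary at level $a$, and let $f$ be a bounded function
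of the heights in $\Lambda$. Write $\varphi^{x,s}$ for $\varphi$ with the
height at $x$ replaced by $s$, and define
\[
\cD_\tau(f)=\sum_{x\in\Lambda}\ \sum_{|s-a|\le w}
\mu^\tau\big(\one_{F_a}\,|f(\varphi^{x,s})-f(\varphi)|\big).
\]
For a rectangle $B$, let $f_B$ be the expectation of $f$ under $\mu^\tau$,
conditioned on $F_a$ and on the heights outside $B$.

\begin{Lemma}\label{thin}
If $B$ is thin, then $\mu^\tau(\one_{F_a}|f-f_B|)\le e^{C(\log
L)^4}\,\cD_\tau(f)$.
\end{Lemma}

\begin{proof}
This is the usual canonical path argument \cite{JS}. Let $\nu$ be the
conditional measure that defines $f_B$, and let $\varphi,\varphi'$ be
independent samples of $\nu$. Exchange their heights one site at a time, going
through $B$ along lines parallel to its short side. Let $(\psi,\psi')$ be the
pair just before $x$ is exchanged. At most $C(\log L)^2$ edges of $B$ join an
exchanged site to one not yet exchanged, and only these edges affect the total
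energy. Each changes it by at most $8\beta w^2$, so
\[
\nu(\varphi)\nu(\varphi')\le e^{C(\log L)^4}\nu(\psi)\nu(\psi').
\]
For fixed $x$ the map $(\varphi,\varphi')\mapsto(\psi,\psi')$ is a bijection.
Therefore
\[
\nu(|f-\nu(f)|)\le e^{C(\log L)^4}\sum_{x\in B}\sum_{\psi,\psi'}
\nu(\psi)\nu(\psi')\,|f(\psi^{x,\psi'_x})-f(\psi)| .
\]
Bound the average over $\psi'_x$ by the sum over $|s-a|\le w$, and integrate
over the heights outside $B$.
\end{proof}

\subsection{Absence of bottlenecks}

\begin{Proposition}\label{nobottle}
There exists $C_2=C_2(\beta)$ with the following property. Let $\tau$ be
elementary, let $f$ be bounded and increasing, and suppose that for some
$t\in\R$ and $\varepsilon>0$,
\[
\mu^\tau(f\le t)\ge\delta,\qquad \mu^\tau(f\ge t+\varepsilon)\ge\delta .
\]
Then $\cD_\tau(f)\ge\varepsilon\exp(-C_2(\log L)^6)$.
\end{Proposition}

\begin{proof}
Shifting all heights, we may assume that $\tau$ is at level $0$. Let $\alpha$
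and $\alpha'$ be the strategies given by Lemma \ref{strat}(3) for the boundary
condition $\tau$ and the events $F_0\cap\{f\le t\}$ and $F_0\cap\{f\ge
t+\varepsilon\}$. By Lemma \ref{fluct} and Theorem \ref{cut}(1),
\[
Y(\alpha),\,Y(\alpha')\ge\tfrac12\delta e^{-k}.
\]
For each rectangle $B$ which is not thin, take the event in Theorem
\ref{cut}(2), and a finite subset of it that carries half of its weight. Lemma
\ref{strat}(3) gives an admissible strategy $\zeta_B$ with
\[
Y(\zeta_B)\ge\tfrac12e^{-k},\qquad
\xi(\zeta_B)\ge w\text{ on }B^+,\qquad \xi(\zeta_B)\le-w\text{ on }B^-.
\]

\smallskip\noindent\emph{A path from $\alpha$ to $\alpha\vee\alpha'$.}
We build a deterministic binary tree. Each vertex carries a rectangle $B$ and
a map $\Psi$ from strategies to strategies. The root carries $\Lambda$ and
$\Psi(p)=\alpha\vee(\alpha'\wedge p)$. A vertex with a thin rectangle is a
leaf. Any other vertex $(B,\Psi)$ has the two children
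\[
\big(B\setminus B^-,\ \Psi(\zeta_B\wedge\cdot\,)\big)\qquad\text{and}\qquad
\big(B\setminus B^+,\ \Psi(\zeta_B\vee\cdot\,)\big).
\]
In each generation one side of the rectangle shrinks by a factor of at most
$3/4$. So the depth is at most $C\log L$, and there are at most $L^C$ vertices.

Let $\bot$ and $\top$ be the strategies identically equal to $0$ and $1$. At a
given vertex let $\xi^-$ and $\xi^+$ be the outputs of $\Psi(\bot)$ and
$\Psi(\top)$. They lie between $\xi(\alpha)$ and $\xi(\alpha\vee\alpha')$, so
they belong to $F_0$ and have boundary condition $\tau$. By distributivity,
\[
\xi(\Psi(p))=(\xi(p)\vee\xi^-)\wedge\xi^+ .
\]
In particular the output of $\Psi(\zeta_B)$ equals $\xi^-$ on $B^-$ and
$\xi^+$ on $B^+$. The two children have the extreme strategies
$(\Psi(\bot),\Psi(\zeta_B))$ and $(\Psi(\zeta_B),\Psi(\top))$. By induction,
at every vertex $\xi^-=\xi^+$ outside $B$.

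Reading the leaves from left to right, we obtain strategies
\[
p^0=\alpha,\ p^1,\ \dots,\ p^M=\alpha\vee\alpha',\qquad M\le L^C,
\]
and thin rectangles $B_1,\dots,B_M$. The outputs $\xi^i=\xi(p^i)$ lie in $F_0$
and satisfy $\xi^{i-1}=\xi^i$ outside $B_i$.

\smallskip\noindent\emph{The laws along the path.}
For $0<i<M$, the strategy $p^i$ has the form
\[
\alpha\vee\big(\alpha'\wedge(\zeta_1\circ(\zeta_2\circ\cdots\circ\zeta_q))\big),
\qquad q\le C\log L,
\]
where each $\circ$ is $\vee$ or $\wedge$ and each $\zeta_j$ is one of the
$\zeta_B$. What matters is that every strategy occurs only once in this
expression. Evaluate it from the inside out. At each operation, call
\emph{discarded} the result of the opposite operation. Lemma \ref{strat}(1)
gives
\[
Y(p^i)\prod_{p\ \text{discarded}}Y(p)\ \ge\
Y(\alpha)\,Y(\alpha')\prod_{j=1}^qY(\zeta_j).
\]
The same holds for $i=M$ with $q=0$. Over the whole path there are $M'\le L^C$
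discarded strategies, all of them admissible. Let $\Gamma$ be the event that
each of them has $Y\le2M'$. By Lemma \ref{strat}(2) and Markov's inequality,
$\bbP(\Gamma)\ge1/2$. On $\Gamma$ we have $Y(p^i)\ge e^{-K}$ for all $i$,
where $K=C(\log L)^6$. Using Lemma \ref{strat}(2) once more,
\begin{equation}\label{density}
\bbP(\Gamma,\ \xi^i=\varphi)\le e^K\mu^\tau(\varphi)\,\one_{F_0}(\varphi).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
We have $f(\xi^0)\le t$ and, since $f$ is increasing, $f(\xi^M)\ge
t+\varepsilon$. Moreover $f_{B_i}(\xi^{i-1})=f_{B_i}(\xi^i)$. By
\eqref{density},
\[
\frac\varepsilon2\le\sum_{i=1}^M\bbE\big[\one_\Gamma|f(\xi^i)-f(\xi^{i-1})|\big]
\le2e^K\sum_{i=1}^M\mu^\tau\big(\one_{F_0}|f-f_{B_i}|\big),
\]
and Lemma \ref{thin} ends the proof.
\end{proof}

\subsection{Putting everything together}
Let $f$ be an increasing eigenfunction of $-\cG$ with eigenvalue
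$\lambda=\gap$, normalized by $\max|f|=1$. Replacing $f(\varphi)$ by
$-f(-\varphi)$ if necessary, we may assume that $f=1$ at the maximal
configuration. Extend $f$ to all heights by truncating them at $\pm L$. The
extension is still increasing.

The next lemma says that if $\lambda$ is small, then $f$ has a small gradient
under all higher boundary conditions as well.

\begin{Lemma}\label{eigen}
If $\tau$ is elementary at a level $a\ge0$, then $\cD_\tau(f)\le e^{C(\log
L)^2}\sqrt\lambda$.
\end{Lemma}

\begin{proof}
Let $\pi^\tau=\mu^\tau(\cdot\,|\,\varphi\ge-L\text{ in }\Lambda)$, and let
$\cG^\tau$ be its heat bath generator. An update of $\varphi$ under
$\cG^\tau$, followed by truncation at $L$, stochastically dominates the update
of $\varphi\wedge L$ under $\cG$. Since $f$ is increasing,
\[
\cG^\tau f(\varphi)\ge\cG f(\varphi\wedge L)=-\lambda f(\varphi).
\]
Now $f+1\ge0$ and $\pi^\tau(\cG^\tau f)=0$, so
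\[
\pi^\tau(-f\,\cG^\tau f)=\pi^\tau\big((f+1)(-\cG^\tau f)\big)
\le\lambda\,\pi^\tau\big((f+1)f\big)\le2\lambda .
\]
The left side is the Dirichlet form of $f$. On $F_a$ we have
$\pi^\tau\ge\mu^\tau$, and every move $\varphi\to\varphi^{x,s}$ inside $F_a$
has rate at least $e^{-Cw^2}$. The claim follows from the Cauchy--Schwarz
inequality.
\end{proof}

Let $\varepsilon=1/(10L^2)$. Suppose that
\begin{equation}\label{absurd}
\cD_\tau(f)<\varepsilon\exp\big(-C_2(\log L)^6\big)
\end{equation}
for every elementary $\tau$ at a level $a\ge0$. Let $t_\tau$ be a median of
$f$ under $\mu^\tau$. Proposition \ref{nobottle}, applied with $t=t_\tau$ and
with $t=t_\tau-\varepsilon$, gives
\begin{equation}\label{conc}
\mu^\tau(|f-t_\tau|\ge\varepsilon)\le2\delta .
\end{equation}

Let $\tau,\tau'$ be elementary at the same level $a\ge0$ and differ at one
site. On $F_a$ the two energies differ by at most $3\beta w$, and $F_a$ has
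probability at least $1/2$ under both measures. Hence
$\mu^{\tau'}\le2e^{6\beta w}\mu^\tau$ on $F_a$. By \eqref{conc} and
\eqref{wdelta},
\[
\mu^{\tau'}(|f-t_\tau|\ge\varepsilon)\le\delta/2+4e^{6\beta w}\delta<1/2,
\]
so that $|t_{\tau'}-t_\tau|\le\varepsilon$.

We can pass from $\tau\equiv2L$ to $\tau\equiv0$ in $8L^2$ such changes. For
$\tau\equiv2L$ we have $t_\tau=1$, because $f=1$ on $F_{2L-1}$. For
$\tau\equiv0$ we have $\pi\le2\mu^0$ and $\pi(f)=0$, so \eqref{conc} gives
$|t_\tau|\le\varepsilon+8\delta$. Thus $1\le8L^2\varepsilon+\varepsilon+8\delta$,
which is false for large $L$.

Therefore \eqref{absurd} fails for some $\tau$, and Lemma \ref{eigen} gives
$\lambda\ge\exp(-C(\log L)^6)$. The bound on the mixing time follows from the
standard inequality $\tmix\le\gap^{-1}(1-\log\min_\Omega\pi)$ and from
$\min_\Omega\pi\ge e^{-CL^4}$. Bounded values of $L$ are absorbed in the
constant. This proves Theorem \ref{main}. \qed

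\section{Proof of Theorem \ref{cut}}\label{equil}

We first find the scales at which one step can both run straight and turn at
a small cost. We then lead many steps through $B$ along disjoint tracks, with
the heights on the two sides pinned. In the last part we remove the pinning.

\subsection{A single step}
For vertices $u,v$ of a finite connected graph $R\subset\Z^2$, define the
\emph{excess}
\[
X_R(u,v)=-\log G_R(u,v)-m(v_1-u_1).
\]
It decreases when $R$ grows. By \eqref{tri},
\begin{equation}\label{subadd}
X_{R\cup R'}(u,v)\le X_R(u,z)+X_{R'}(z,v).
\end{equation}
A single edge, crossed in either direction, has excess at most $2\beta$. Let
$Q(r,h)$ be the grid $[-r,r]\times[-h,h]$, and put $\kappa=\log(32L)$.

\begin{Lemma}\label{exit}
Let $1\le r,h\le4L$. There is a point $z$ on the right side or the top side
of $Q=Q(r,h)$, with $z_1,z_2\ge0$, such that $X_Q(0,z)\le\kappa$.
\end{Lemma}

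\begin{proof}
Let $\Sigma$ be the boundary of $Q$. We claim that
$\sum_{z\in\Sigma}G_Q(0,z)e^{mz_1}\ge1$. Otherwise there is $m'>m$ with
$\sum_{z\in\Sigma}G_Q(0,z)e^{m'z_1}<1$. Fix $v=ne_1$ and a large box $R'$, and
let $u\in R'$ maximize $G_{R'}(u,v)e^{m'(v_1-u_1)}$. If $v\notin u+Q$, then
\eqref{LR} with $R=(u+Q)\cap R'$ shows that the maximum is strictly smaller
than itself. So $v\in u+Q$, and the maximum is at most $e^{m'r}$. Hence
$G(0,ne_1)\le e^{m'(r-n)}$ for all $n$, which contradicts the definition of
$m$.

Since $|\Sigma|\le32L$, some $z\in\Sigma$ has $X_Q(0,z)\le\kappa$. Replacing
$z$ by $(|z_1|,|z_2|)$ does not increase the excess.
\end{proof}

Say that $(r,h)$ is \emph{flat} if, for every $1\le s\le r$, some point $z$ on
the right side of $Q(s,h)$ has $X_{Q(s,h)}(0,z)\le\kappa$. We consider only
$r,h\le4L$. Three properties will be used.
\begin{enumerate}
\item[(a)] A flat pair remains flat if $r$ decreases or $h$ increases.
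\item[(b)] If $(r,h)$ is not flat, then for every $1\le y\le h$ there is
$0\le x\le r$ with $X_{Q(r,y)}(0,(x,y))\le\kappa$.
\item[(c)] If $h\ge r$, then $(r,h)$ is flat.
\end{enumerate}
Property (a) is clear. For (b), the pair $(r,y)$ is not flat, so for some
$s\le r$ the point given by Lemma \ref{exit} in $Q(s,y)$ lies on the top side.
For (c), apply Lemma \ref{exit} in $Q(s,s)$. If $z$ lies on the top side,
exchange its two coordinates; this does not increase the excess.

Define a sequence of scales by $(r_0,h_0)=(1,1)$ and, as long as $r_i\le L$,
\[
(r_{i+1},h_{i+1})=
\begin{cases}(2r_i,h_i)&\text{if $(2r_i,h_i)$ is flat},\\
(r_i,2h_i)&\text{otherwise}.\end{cases}
\]
By (c), $h_i\le2r_i$, so the sequence has at most $C\log L$ terms. By (a) and
induction,
\begin{equation}\label{critical}
(r_i,h_i)\text{ is flat, and if }h_i\ge2\text{ then }(2r_i,h_i/2)\text{ is not flat}.
\end{equation}
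A \emph{cell of type $i$} is a translate of the grid
$[0,x]\times[-2h_i,2h_i]$, with $0\le x\le10r_i$. It is \emph{full} if
$x=10r_i$.

\begin{Lemma}\label{cell}
Let $r_i\le L$ and $R=[0,x]\times[-2h_i,2h_i]$, with $0\le x\le10r_i$. Then
\[
X_R(0,(x,y))\le C(\log L)^2
\]
if $y=0$, and also if $R$ is full and $|y|\le h_i$.
\end{Lemma}

\begin{proof}
Write $(r,h)=(r_i,h_i)$. For $s\le r$, flatness gives a passage from $0$ to
some $(s,y')$ in $Q(s,h)$. Its mirror image leads from $(s,y')$ to $(2s,0)$.
So a step can advance horizontally by $2s$ inside $[-s,3s]\times[-h,h]$, with
excess at most $2\kappa$.

To go from $0$ to $(x,0)$, start with one edge. At abscissa $x'$, advance by
$2s$ with $s=\min\{r,x',\lfloor(x-x')/3\rfloor\}$, as long as $s\ge1$. Finish
with at most two edges. This takes at most $C\log L$ moves, all of them inside
$[0,x]\times[-h,h]$, and \eqref{subadd} gives the case $y=0$.

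Now let $x=10r$ and, by symmetry, $0<y\le h$. If $h=1$, add one vertical edge.
Otherwise go straight to $(2r,0)$. By \eqref{critical} and (b), we can rise by
$y$ in at most two moves of height at most $h/2$. Each of them advances by at
most $2r$ and takes place in a translate of $Q(2r,h/2)$. Then go straight to
$(10r,y)$. All these moves stay in $R$.
\end{proof}

A \emph{track} is a chain of cells, one in each of a sequence of vertical
strips which we call \emph{columns}. Consecutive columns are at distance one,
and consecutive cells are joined by a single horizontal edge. The track enters
each cell at mid-height. In a full cell of type $i$ it may rise or fall by at
most $h_i$, and in any other cell it stays level. By Lemma \ref{cell}, a track
with $n$ cells has excess at most $Cn(\log L)^2$ from its left end to its
right end. By symmetry this does not depend on the end from which the track is
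built.

\begin{proof}[Proof of Theorem \ref{cut}(1)]
By \eqref{onestep} we must bound $X_{\Lambda^*}(u,v)$ when $u_1\le v_1$ and
$|u_2-v_2|\le1$. At the price of two edges we may assume that $u_2=v_2$ and
that $v_1-u_1$ is even. By reflection we may assume that $u_2\le L/2$.

Go up five edges from $u$, and build a track towards the right. For
$j=0,1,\dots$ use $100$ full cells of type $j$, in which the height above $u$
goes from $5h_j$ to $5h_{j+1}$. Stop at the abscissa $(u_1+v_1)/2$, shortening
the last cell and keeping it level. If type $j\ge1$ is reached, then
$1000r_{j-1}\le L/2$. The cells of that type therefore reach at most
$12h_j\le48r_{j-1}\le L/40$ above $u$, so the track lies in $\Lambda^*$. It
has at most $C\log L$ cells. Joining it to its mirror image gives
$X_{\Lambda^*}(u,v)\le C(\log L)^3$.
\end{proof}

\subsection{Non-intersecting steps}
Let $N=6w$. A path in $\Lambda^*$ from the upper to the lower boundary path
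which only moves right or down divides $\Lambda\cup\partial\Lambda$ into a
\emph{lower} part, towards $(0,0)$, and an \emph{upper} part.

\begin{Lemma}\label{tracks}
If $C_1$ is large enough, then for every rectangle $B$ as in Theorem
\ref{cut}(2) there are opposite thirds $B^\pm$ and vertex-disjoint subgraphs
$R_1,\dots,R_N$ of $\Lambda^*$ with the following properties.
\begin{enumerate}
\item $R_j$ contains a path $\gamma_j$, moving right or down, from a point
$u^j$ of the upper boundary path to a point $v^j$ of the lower one. The set
$B^+$ lies in its lower part and $B^-$ in its upper part.
\item No cycle of $R_j$ surrounds a site of $B^+\cup B^-$.
\item $X_{R_j}(u^j,v^j)\le C(\log L)^4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $B$ have width $b_1$ and height $b_2$. Put $P=100N$ and $P'=C_3N\log L$,
where the constant $C_3$ is fixed below. For large $C_1$ both sides of $B$ are
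at least $P'\ge P$. Let $i$ be the last index with $r_i\le b_1/P'$ and $h_i\le
b_2/P$. Then at least one of the following holds:
\[
\text{(H)}\quad b_1<2P'r_i,\qquad\qquad\text{(V)}\quad b_2<2Ph_i .
\]
We choose one that does. In case (H), $B^+$ and $B^-$ are the bottom and top
thirds of $B$. In case (V) they are the left and right thirds.

We build $N$ tracks, which use the same columns. They start at the center of
$B$, at mutual distance $5h_i$, so that their cells lie well inside the middle
third of the rows of $B$. We describe their left halves, which are built going
left and never move down. The right halves are built in the same way after a
rotation by $\pi$. In a column of type $j$, consecutive tracks will always
enter at distance between $5h_j$ and $10h_j$. Their cells are then disjoint.

\smallskip\noindent\emph{Leaving $B$.}
In case (H) the tracks stay level, in columns of type $i$, until they have
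passed the left side of $B$. This takes at most $P'$ columns. We then define
$y_0$ so that their heights are $y_0+5qh_i$, $q=1,\dots,N$.

In case (V) let $y_0$ be the height of the top side of $B$. The tracks rise
together, in columns of type $i$, until their heights are $y_0+5qh_i$. This
takes at most $2P$ columns.

\smallskip\noindent\emph{Widening.}
For $j=i,i+1,\dots$ we use $5N$ columns of type $j$ to go from the heights
$y_0+5qh_j$ to the heights $y_0+5qh_{j+1}$. If $h_{j+1}=h_j$, the tracks stay
level. Otherwise the $q$-th track rises by $h_j$ in each of the first $5q$
columns. All the cells used here lie above the height $y_0$.

\smallskip\noindent\emph{Ending on the left side.}
As soon as the left side of $\Lambda^*$ is reached, at whatever stage of the
construction, the tracks end there. The last column is shortened and crossed
level. In particular only types with $r_j\le L$ are used.

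\smallskip\noindent\emph{Ending on the top side.}
Let $d_1<\dots<d_N$ be the distances of the tracks from the top side of
$\Lambda^*$. We interrupt the construction the first time that $d_1\le6h_j$
after a column of type $j$. At the start of that column $d_1>3h_j$, because
$h$ at most doubles from one column to the next. So $d_1>2h_j$ at its end, and
all the cells used so far lie in $\Lambda^*$.

After the interruption we go through the types $j'=j,j-1,\dots,0$. At the
beginning of type $j'$ we have $2h_{j'}\le d_1\le6h_{j'}$, and the gaps are
between $5h_{j'}$ and $10h_{j'}$. The differences $d_q-(5q-3)h_{j'}$ are thus
non-decreasing in $q$ and lie in $[0,5Nh_{j'}]$. In each of $5N$ columns of
type $j'$, let every track rise by the minimum of $h_{j'}$ and its remaining
difference. The gaps stay in the required range. At the end
$d_q=(5q-3)h_{j'}$, which fulfills the conditions for type $j'-1$.

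After type $0$ we have $d_q=5q-3$. The $q$-th track from the top then follows
$q$ edges to the left and goes straight up to the top side. It stops earlier
if it meets the left side. These final paths are disjoint and have length at
most $6N$.

\smallskip\noindent\emph{Verification.}
Each track has at most $CN\log L\le C(\log L)^2$ cells, so (3) follows from
Lemma \ref{cell}. It contains a path moving right or down, and each of its
cycles lies within one cell. It remains to locate $B^\pm$.

In case (H) there is no interruption before the tracks leave $B$, since their
distance from the top side is at least $b_2/3>6h_i$. They therefore cross the
vertical strip of $B$ within the middle third of its rows.

In case (V), consider the stage of leaving $B$, together with the ending on
the top side if the interruption occurs during this stage. Their total width
is at most
\[
\big(2P+5N(i+1)\big)(10r_i+1)+N\le CN(\log L)\,r_i,
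\]
with $C$ independent of $C_3$. This is at most $b_1/10$ if $C_3$ is large. So
before reaching the left third of $B$, the tracks have either ended on the top
side or risen above $B$, and in the latter case their cells remain above $B$.
The symmetric statement holds for the right third. This proves (1) and (2) in
both cases.
\end{proof}

\subsection{Removing the pinning}
We now prove Theorem \ref{cut}(2). Let $A=3w=N/2$ and, with the notation of
Lemma \ref{tracks}, let
\[
\psi=-A+\sum_{j=1}^N\one_{\{\text{lower part of }\gamma_j\}} .
\]
Then $\psi=A$ on $B^+$ and $\psi=-A$ on $B^-$. The boundary condition $\sigma$
of $\psi$ is admissible and, by \eqref{modular},
$I(\sigma)=\sum_jm(v^j_1-u^j_1)$.

Let $E$ be the set of configurations with boundary condition $\sigma$ that
equal $\pm A$ on $B^\pm$. For $V\subset\Lambda$ let $\cL_V$ be the lattice of
gradients of the configurations that vanish on $\partial\Lambda\cup V$, and
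write $Z_V=\rho(\cL_V)$. Thus $W(E)=\rho(\cL_{B^+\cup B^-}+\nabla\psi)$.

Let $\cM$ be the lattice of sourceless flows supported on $\bigcup_jR_j$. By
Lemma \ref{tracks}(2), $\cM\subset\cL_{B^+\cup B^-}$. The flow $\nabla\psi$ is
the sum of the unit flows along the $\gamma_j$, and the $R_j$ are disjoint.
Hence \eqref{RS1} and Lemma \ref{tracks}(3) give
\begin{equation}\label{pinned}
\frac{W(E)}{Z_{B^+\cup B^-}}\ge\frac{\rho(\cM+\nabla\psi)}{\rho(\cM)}
=\prod_{j=1}^NG_{R_j}(u^j,v^j)\ge e^{-I(\sigma)-C(\log L)^5}.
\end{equation}

Let $E^\pm$ be the set of configurations with constant boundary condition
$\pm2w$ and all heights within $w$ of this constant. By Lemma \ref{fluct},
$W(E^\pm)\ge Z/2$. Two applications of \eqref{AD} give
\begin{equation}\label{melt}
W(E)\,W(E^+)\,W(E^-)\le W(E\vee E^+)\;W(E\wedge E^+\wedge E^-)\;W(E^*),
\end{equation}
where $E^*=(E\wedge E^+)\vee E^-$. The three sets on the right have the
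admissible boundary conditions
\[
\sigma^+=\sigma\vee2w,\qquad\sigma^-=\sigma\wedge(-2w),\qquad
\tau=(\sigma\wedge2w)\vee(-2w).
\]
Each non-trivial level set of $\sigma$ appears in exactly one of them, so
$I(\sigma)=I(\sigma^+)+I(\sigma^-)+I(\tau)$.

The elements of $E\vee E^+$ equal $A$ on $B^+$. By \eqref{RS1} for
$\cL_{B^+}\subset\cL_\emptyset$ and by Lemma \ref{upper},
\[
W(E\vee E^+)\le Z_{B^+}\,\frac{Z^{\sigma^+}}{Z}\le Z_{B^+}e^{-I(\sigma^+)} .
\]
In the same way $W(E\wedge E^+\wedge E^-)\le Z_{B^-}e^{-I(\sigma^-)}$. Finally
$Z_{B^+}Z_{B^-}\le Z\,Z_{B^+\cup B^-}$ by \eqref{RS2}. Inserting these bounds
and \eqref{pinned} in \eqref{melt}, we find
\[
W(E^*)\ge\tfrac14\,Z\,e^{-I(\tau)-C(\log L)^5}.
\]
On $B^+$ every element of $E^*$ agrees with an element of $E^+$, and so is at
least $w$. On $B^-$ it agrees with an element of $E^-$, and so is at most
$-w$. This proves Theorem \ref{cut}(2) for $C_1$ large enough, and with it
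Theorem \ref{main}. \qed

\end{document}
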